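# The optimal rate of gap universality for Wigner matrices with arbitrary entries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős and Yau proved that a single bulk eigenvalue gap of a generalized Wigner matrix has the same law as the corresponding Gaussian gap, up to an error $N^{-c}$ with a small unspecified $c$. We prove that the error is $O(N^{-1+\varepsilon})$, even in Kolmogorov distance, and that the exponent $1$ is optimal. No smoothness, moment matching or condition on the support of the entries is needed, so symmetric $\pm1$ matrices are included. Our estimate also applies to rare events. It shows that the smallest bulk gaps are universal in both symmetry classes. These results prove two conjectures of Zhang in their strong forms.

## 1. Introduction

Let $(\mathbb F,\beta)$ be $(\mathbb R,1)$ or $(\mathbb C,2)$. The *coordinates* of a self-adjoint $N\times N$ matrix over $\mathbb F$ are its diagonal entries, the real parts of its entries above the diagonal and, if $\beta=2$, their imaginary parts. We write $H=\sum_e h_eE_e$ accordingly. There are at most $N^2$ coordinates. Each $E_e$ has at most two nonzero entries, of modulus one.

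As in [3, 17], $H$ is a *generalized Wigner matrix* if the variables $\xi_e=\sqrt N h_e$ are independent and centered and, for a fixed $c_0>0$,
$$
c_0\le \operatorname{Var}\xi_e\le c_0^{-1},\qquad \mathbb P(|\xi_e|>x)\le c_0^{-1}e^{-x^{c_0}},\qquad \sum_j\mathbb E|H_{ij}|^2=1\ \text{ for all } i .
$$
The laws may depend on $e$ and $N$.

Let $W$ be an independent GOE matrix ($\beta=1$) or GUE matrix ($\beta=2$), with density proportional to $e^{-\beta N\operatorname{tr}W^2/4}$. Eigenvalues are listed in increasing order, and
$$g_k(H)=N\big(\lambda_{k+1}(H)-\lambda_k(H)\big).$$
Fix $\alpha\in(0,1/2)$. We call $k$ a *bulk label* if $\alpha N\le k\le(1-\alpha)N$.

### Previous results

Tao [15] found the limit law of a single GUE gap. Erdős and Yau [6, Theorem 2.2] proved that the expectation of a compactly supported observable $O$ of finitely many consecutive bulk gaps differs from its Gaussian value by at most $CN^{-c}\|O'\|_\infty$, for some small $c>0$.

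Bourgade [3] proved an optimal relaxation estimate for gaps under Dyson Brownian motion. For entries with a *smooth density* he deduced universality of the smallest gaps. For such entries, his estimate and the reverse heat flow of [5] also give the rate $N^{-1+\varepsilon}$ for a single gap; see [11] for the analogue at the edge.

Without smoothness, the best results I know are due to Zhang [17]. He proved the Kolmogorov rate $N^{-1/2+\varepsilon}$ when the entries are supported on at least $p(\varepsilon)$ points, where $p(\varepsilon)$ grows as $\varepsilon\to0$. He also proved universality of the smallest bulk gap for *complex* matrices whose entries have sufficiently many support points. He made two conjectures [17, §1.3]:

1. The Kolmogorov rate is $N^{-1+\varepsilon}$.
2. The smallest bulk gap is universal in the real case too.

The strong forms of these conjectures assert that two support points suffice. For real matrices with discrete entries, the known lower bound on the smallest spacing was $N^{-2+o(1)}$, due to Nguyen, Tao and Vu [12]. The conjectured order is $N^{-3/2}$.

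### New results

For labels $k_1,\dots,k_q$ put $\mathbf g=(g_{k_1},\dots,g_{k_q})$. For $B\subset\mathbb R^q$, let $\partial_\eta B$ be the set of points within $\ell^\infty$-distance $\eta$ of the boundary of $B$.

**Theorem 1.** For all $q\ge1$ and $\varepsilon,D>0$ there is $C=C(q,\varepsilon,D,\alpha,c_0)$ such that, for every generalized Wigner matrix $H$, all bulk labels $k_1,\dots,k_q$ and every Borel set $B\subset\mathbb R^q$,
$$
\big|\mathbb P(\mathbf g(H)\in B)-\mathbb P(\mathbf g(W)\in B)\big|\le C\,\mathbb P\big(\mathbf g(W)\in\partial_{N^{-1+\varepsilon}}B\big)+CN^{-D}.
$$

**Corollary 2 (optimal rate).** In the same setting:

(a) For every bounded Lipschitz function $O$ on $\mathbb R^q$,
$$|\mathbb E\,O(\mathbf g(H))-\mathbb E\,O(\mathbf g(W))|\le CN^{-1+\varepsilon}\operatorname{Lip}(O)+CN^{-D}\|O\|_\infty .$$

(b) For every product of intervals $B$,
$$|\mathbb P(\mathbf g(H)\in B)-\mathbb P(\mathbf g(W)\in B)|\le CN^{-1+\varepsilon}.$$
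In particular, the Kolmogorov distance satisfies $d_K(g_k(H),g_k(W))\le CN^{-1+\varepsilon}$.

(c) If $H$ is real and the $\xi_e$ are i.i.d. with a law not depending on $N$, for example uniform on $\{\pm1\}$, then
$$\max_{k\text{ bulk}}d_K\big(g_k(H),g_k(W)\big)=N^{-1+o(1)}.$$

**Corollary 3 (smallest gaps).** Let $I$ be the interval between the $\alpha$- and $(1-\alpha)$-quantiles of the semicircle law, and put
$$\mathsf c_1=\frac1{96\pi}\int_I(4-y^2)^{3/2}dy,\qquad \mathsf c_2=\frac1{144\pi^2}\int_I(4-y^2)^2dy.$$
For generalized Wigner matrices and each $x>0$, the number $\mathcal N_H(x)$ of bulk labels with $g_k(H)\le xN^{-1/(\beta+1)}$ converges in law to a Poisson variable of mean $\mathsf c_\beta x^{\beta+1}$. In particular,
$$
\mathbb P\Big(N^{\frac{\beta+2}{\beta+1}}\min_{k\text{ bulk}}(\lambda_{k+1}-\lambda_k)>x\Big)\longrightarrow e^{-\mathsf c_\beta x^{\beta+1}} .
$$

Corollary 2(a) sharpens the equal-label estimate of Erdős and Yau. Corollaries 2(b) and 3 prove the strong forms of both conjectures. We do not treat the comparison of different labels, or the $\beta$-ensembles of [6].

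### Method

Relaxation gives the error $N^{-1+\varepsilon}$ only when the matrix has a Gaussian component of variance almost $1$. No such matrix approximates $H$ well enough. Instead, we write the law of the gaps of $H$ as a *signed combination* of boundedly many such laws, by Richardson extrapolation. This plays the role of the reverse heat flow of [5], but needs no density.

The first extrapolation (Sections 3 and 4) lowers the required Gaussian variance from $N^{-b}$ to $N^{-2+b}$, for any small $b$. It rests on a Malliavin-type integration by parts localized in the spectrum.

The second (Sections 5 and 6) removes the remaining Gaussian component. It uses the smoothing produced by resampling a few entries. For this we must exclude arithmetic structure in the eigenvectors, which we do by a net argument in the tradition of Rudelson and Vershynin [14] and of [12]. That nonarithmetic weights improve the Berry–Esseen bound is familiar from [9].

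## 2. Inputs and conventions

Throughout, $N$ is large. Constants may depend on all fixed parameters, but not on $N$, the labels or $B$. A quantity is *negligible* if it is $O(N^{-A})$ for every $A$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability.

We write $|\cdot|$ for Euclidean and Hilbert–Schmidt norms, $\|\cdot\|$ for the operator norm, and $\mathbf e_i$ for the standard basis vectors. Let $\gamma_k$ be the $k/N$-quantile of the semicircle law on $[-2,2]$.

The proof of Theorem 1 uses three known results.

**(I1) Local law and rigidity** [7, Theorems 2.1 and 2.2]. Let $H$ be a generalized Wigner matrix and $\kappa>0$. Then w.o.p. $\|H\|\le3$,
$$
\sup_{|x|\le3}\max_{i,j}\big|(H-x-\mathrm iN^{-1+\kappa})^{-1}_{ij}\big|\le2,\qquad \max_{\alpha N/2\le k\le(1-\alpha/2)N}|\lambda_k-\gamma_k|\le N^{-1+\kappa}.
$$
The first bound implies $\|u\|_\infty^2\le 2N^{-1+\kappa}$ for all unit eigenvectors $u$. These statements also hold for $(1+O(1/N))H$, and hence for $W$.

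**(I2) Relaxation** ([3, §3]; restated in [17, §2]). Let $H$ be a generalized Wigner matrix, $\kappa>0$ and $N^{-1/2}\le T<1$. The spectrum of $e^{-T/2}H+\sqrt{1-e^{-T}}\,W$ can be coupled with that of a GOE/GUE matrix so that, w.o.p., corresponding bulk gaps $g_k$ differ by at most $N^{\kappa}/(NT)$.

Since the entry laws may depend on $N$, both (I1) and (I2) are uniform over ensembles with a given $c_0$.

**(I3) Meyer's inequality** [13, §1.5]. Let $Z$ be a standard Gaussian vector, let $\mathsf D$ be the gradient in $Z$, and let $\delta(X)=\langle Z,X\rangle-\operatorname{div}X$ be its adjoint. For $1<p<\infty$,
$$\max_{j\le n}\big\||\mathsf D^j\delta(X)|\big\|_{L^p}\le C_{n,p}\max_{j\le n+1}\big\||\mathsf D^jX|\big\|_{L^p},$$
where $C_{n,p}$ does not depend on the dimension.

For a resolvent $G=(Y-x-\mathrm iy)^{-1}$ we have the Ward identity $|G\mathbf e_i|^2=|G^*\mathbf e_i|^2=\operatorname{Im}G_{ii}/y$. It gives $|\partial_yG_{ij}|\le y^{-1}\max_{i,j}|G_{ij}|$, and hence the standard fact that
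$$y\mapsto y\max_{i,j}|G_{ij}(x+\mathrm iy)|\quad\text{is nondecreasing on }(0,\infty).\tag{1}$$

From now on fix $q$, the labels, $\varepsilon$ and $D$. Put
$$b=\min(\varepsilon,1)/30,\qquad K=\{k_a,\,k_a+1:1\le a\le q\},$$
and let $\mu$ be the law of $\mathbf g(W)$. Call a random vector $X\in\mathbb R^q$ *$\eta$-universal* if
$$|\mathbb P(X\in B)-\mu(B)|\le C\mu(\partial_\eta B)+CN^{-D}\quad\text{for all Borel }B.$$

**Lemma 4.** (a) If $X$ is $\eta$-universal and $\|X-X'\|_\infty\le\eta'$ w.o.p., then $X'$ is $(\eta+\eta')$-universal.

(b) Fix $m$. Suppose that $X_1,\dots,X_m$ are $\eta$-universal and that, uniformly in $B$,
$$\sum_{j=0}^m(-1)^j\binom mj\mathbb P(X_j\in B)=O(N^{-D}).$$
Then $X_0$ is $\eta$-universal.

*Proof.* (a) Let $B^+=B\cup\partial_{\eta'}B$ and $B^-=B\setminus\partial_{\eta'}B$. Up to negligible errors,
$$\mathbb P(X\in B^-)\le\mathbb P(X'\in B)\le\mathbb P(X\in B^+).$$
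The set $B^+\setminus B^-$ and the boundaries of $B^\pm$ lie in $\partial_{\eta'}B$. The claim follows.

(b) This holds because $\sum_j(-1)^j\binom mj=0$. ∎

## 3. Smoothing by a small Gaussian component

Let $0<\kappa<1/2$ and $I_k=(\gamma_k-N^{-1+\kappa},\gamma_k+N^{-1+\kappa})$. Consider a function
$$F(Y)=\phi\big((\lambda_k(Y))_{k\in K}\big),$$
where $\phi$ is Borel, $|\phi|\le1$, and $\phi=0$ outside $\prod_{k\in K}I_k$. Define
$$
P_sF(A)=\mathbb EF(A+\sqrt sW),\qquad \Lambda_s=\max\{1,(Ns)^{-1/2}\},
$$
$$
\Gamma(Y)=1+\sup_{|x|\le2}\max_{i,j}|(Y-x-\mathrm i/N)^{-1}_{ij}|\le N+1 .
$$
Let $\partial_e$ be the derivative in $A$ in the direction $E_e$.

**Lemma 5.** For each $l\ge1$ there is $C_l$ such that, for all deterministic self-adjoint $A$, all $s>0$ and all coordinates $e_1,\dots,e_l$,
$$
|\partial_{e_1}\cdots\partial_{e_l}P_sF(A)|\le C_lN^{2\kappa l}\Lambda_s^{\,l}\;\mathbb E\,\Gamma(A+\sqrt sW)^{C_l}.
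$$

Differentiating the Gaussian density directly would cost $\sqrt{N/s}$ per derivative. For $s\le1/N$, the lemma gains almost a factor $N$ per derivative.

*Proof.* Since $P_s=P_{s-1/N}P_{1/N}$ for $s>1/N$, we may assume $s\le1/N$. The derivative in question is the integral of $\phi$ against a finite signed measure. We may therefore also assume $\phi\in C_c^\infty(\prod I_k)$.

Write $Y=A+\sqrt sW=A+\sigma Z$. Here $Z$ is standard Gaussian for the inner product $\langle S,S'\rangle=\operatorname{tr}SS'$, and $\sigma^2=2s/(\beta N)$. Thus
$$\sigma N\le\sqrt2,\qquad(\sigma N)^{-1}\le\Lambda_s .\tag{2}$$

*Step 1: integration by parts.* Choose a smooth real function $\chi$ equal to $1$ on $\bigcup_{k\in K}I_k$, with $|\chi^{(n)}|\le C_nN^n$. We may take its support to be a subset of $(-2,2)$ of measure at most $CN^{-1+\kappa}$. Set
$$X_e=\sigma^{-1}\chi(Y)E_e\chi(Y).$$

The function $F$ is Lipschitz. Almost surely $Y$ has simple spectrum, and then $\nabla F(Y)=\sum_{k\in K}(\partial_k\phi)\,u_ku_k^*$, where the $u_k$ are the eigenvectors of $Y$. If this gradient is nonzero, then $\chi(\lambda_k)=1$ for all $k\in K$. Hence
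$$\partial_e[F(Y)]=\langle \mathsf D[F(Y)],X_e\rangle.$$
Repeated Gaussian integration by parts gives
$$
\partial_{e_l}\cdots\partial_{e_1}P_sF(A)=\mathbb E[F(Y)\Psi_l],\qquad \Psi_0=1,\quad \Psi_j=\partial_{e_j}\Psi_{j-1}+\delta(\Psi_{j-1}X_{e_j}).
$$
Here $\partial_e$ acts at fixed $Z$. The $\Psi_j$ are smooth, and their derivatives grow at most polynomially in $Z$.

Let $\|\Psi\|_{n,p}$ be the largest $L^p$ norm of $|\mathsf D^j\partial^a\Psi|$ with $a+j\le n$, where $\partial^a$ denotes any product of $a$ operators $\partial_e$. These operators commute with $\mathsf D$ and $\delta$. By (I3), Leibniz's rule and Hölder's inequality,
$$\|\Psi_j\|_{n,p}\le C\|\Psi_{j-1}\|_{n+1,2p}\big(1+\|X_{e_j}\|_{n+1,2p}\big).$$
Consequently
$$\mathbb E|\Psi_l|\le C\Big(1+\max_e\|X_e\|_{l,2^{l+1}}\Big)^l.\tag{3}$$

*Step 2: derivatives of $X_e$.* Let $G=(Y-x-\mathrm iy)^{-1}$ with $|x|\le2$ and $0<|y|\le1/N$. Put $\Theta=\Gamma(Y)/(N|y|)$. By (1) and the Ward identity,
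$$|G_{ij}|\le\Theta,\qquad |G\mathbf e_i|\le\sqrt N\,\Theta.$$
So a chain $R=GE_eG\cdots E_{e'}G$ with $n$ resolvents satisfies $|R\mathbf e_i|\le C\sqrt N\Theta^n$. Summing over columns gives $|R|\le CN\Theta^n$.

Evaluated on directions $S_1,\dots,S_j$, the tensor $\mathsf D^j\partial^a(G\mathbf e_i)$ is a sum of boundedly many terms. Up to the order of the $S$'s, each has the form
$$\pm\sigma^jR_0S_1R_1\cdots S_jR_j\mathbf e_i,$$
where the chains $R_0,\dots,R_j$ contain $a+j+1$ resolvents in total. If $S$ runs over an orthonormal family of matrices, then $\sum_S|RSv|^2\le|R|^2|v|^2$. Applying this $j$ times and using (2), we get
$$|\mathsf D^j\partial^a(G\mathbf e_i)|\le C(\sigma N)^j\sqrt N\,\Theta^{a+j+1}\le C\sqrt N\,\Theta^{l+1}\qquad(a+j\le l).$$

Take a smooth $\vartheta$ supported in $[-1,1]$ and equal to $1$ near $0$, and set
$$\tilde\chi(x+\mathrm iy)=\vartheta(Ny)\sum_{n\le l+1}\chi^{(n)}(x)\frac{(\mathrm iy)^n}{n!}.$$
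Then $|\bar\partial\tilde\chi|\le CN(N|y|)^{l+1}$, and the support of $\tilde\chi$ has area at most $CN^{-2+\kappa}$. The Helffer–Sjöstrand formula $\chi(Y)=\pi^{-1}\int\bar\partial\tilde\chi\;G\,dx\,dy$ gives
$$|\mathsf D^j\partial^a(\chi(Y)\mathbf e_i)|\le CN^{-1/2+\kappa}\Gamma(Y)^{l+1}.$$

Finally, $\sigma X_e$ is a sum of at most two outer products $(\chi(Y)\mathbf e_i)(\chi(Y)\mathbf e_{i'})^*$, with coefficients of modulus one. By (2),
$$|\mathsf D^j\partial^aX_e|\le C\Lambda_sN^{2\kappa}\Gamma(Y)^{2l+2}\qquad(a+j\le l).$$
Inserting this into (3) proves the lemma. ∎

## 4. The first extrapolation

**Proposition 6.** Uniformly in $s\in[N^{-2+b},N^{-1}]$, the vector $\mathbf g(H+\sqrt sW)$ is $N^{-1+2b}$-universal.

*Proof.* *Step 1: a path that preserves three moments.* Let $\nu_e$ be the law of $h_e$. Let $\omega_e\le2/N$ be the variance of the corresponding coordinate of $W$, and put $\omega=\sum_j\mathbb E|W_{ij}|^2=1+(2-\beta)/N$. Set $L=4/c_0$, so that
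$$v_e:=\mathbb Eh_e^2-\omega_e/L\ge c_0/(2N).$$

Let $\nu'_e$ be the centered law on the two roots of $x^2-(\mathbb Eh_e^3/v_e)x-v_e$. It has variance $v_e$, third moment $\mathbb Eh_e^3$, and atoms of size $O(N^{-1/2})$.

For $0\le t\le1/L$, let $A_t$ be independent of $W$ and have independent coordinates with laws
$$\nu_{e,t}=(1-Lt)\nu_e+Lt\,\nu'_e.$$
Put
$$Y_t=A_t+\sqrt{s+t}\,W.$$
Then $Y_0$ has the law of $H+\sqrt sW$. The first three moments of each coordinate of $Y_t$ do not depend on $t$. Moreover, $Y_t/\sqrt{1+s\omega}$ is a generalized Wigner matrix, with uniform constants.

Fix an integer $m$ with $b(m-1)\ge D+3$, and take $\kappa=1/(16m)$ in Section 3. Let $F(Y)$ be the indicator that $\mathbf g(Y)\in B$ and that $\lambda_k(Y)\in I_k$ for all $k\in K$. By rigidity,
$$f(t):=\mathbb EF(Y_t)=\mathbb E\,P_{s+t}F(A_t)$$
differs negligibly from $\mathbb P(\mathbf g(Y_t)\in B)$.

*Step 2: derivatives along the path.* We claim that
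$$|f^{(m)}(t)|\le CN\Lambda_{s+t}^{4m}.\tag{4}$$

We have $P_{s+t}=\prod_e\exp((s+t)\mathcal L_e)$, where $\mathcal L_e=\frac12\omega_e\partial_e^2$. Apply Leibniz's rule over the coordinates. Suppose the factor belonging to $e$ is differentiated $j\ge1$ times in $t$. Then integration of $P_{s+t}F$ against $\nu_{e,t}$ is replaced by the functional
$$\ell_{e,j}(\psi)=\nu_{e,t}(\mathcal L_e^{\,j}\psi)+jL\,(\nu'_e-\nu_e)(\mathcal L_e^{\,j-1}\psi).$$

By the choice of $\nu_e'$, the functional $\ell_{e,1}$ annihilates $1,x,x^2,x^3$, and $\nu_e'-\nu_e$ annihilates $1,x$. Put $\bar\jmath=\max(j,2)$. Taylor's formula at $0$, with integral remainder, gives
$$\ell_{e,j}(\psi)=\int\psi^{(2\bar\jmath)}\,d\varrho_{e,j}$$
for a signed measure $\varrho_{e,j}$ of total variation at most $CN^{-\bar\jmath}$. By the tail assumption, its variation outside $[-N^{-1/3},N^{-1/3}]$ is negligible. We may discard that part, because Lemma 5 bounds all the relevant derivatives by a fixed power of $N$.

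Consider a term in which distinct coordinates $e_1,\dots,e_p$ are differentiated $j_1,\dots,j_p$ times, with $\sum j_a=m$. It involves a derivative of $P_{s+t}F$ of order $\sum2\bar\jmath_a\le4m$. This derivative is evaluated at a matrix $A'$, obtained from $A_t$ by replacing these $p$ coordinates with numbers of modulus at most $N^{-1/3}$.

W.o.p., $Y'=A'+\sqrt{s+t}\,W$ differs from $Y_t$ in at most $2m$ entries, each by $O(N^{-1/3})$. The resolvent identity then gives
$$\Gamma(Y')\le\Gamma(Y_t)+CN^{-1/3}\Gamma(Y_t)\Gamma(Y').$$
By (I1) and (1), $\Gamma(Y_t)\le N^{c}$ w.o.p. for every $c>0$. Hence $\Gamma(Y')\le2\Gamma(Y_t)$ w.o.p., and every fixed moment of $\Gamma(Y')$ is $O(N^{1/2})$.

Since $N^{8\kappa m}=N^{1/2}$, Lemma 5 bounds the term by
$$CN\prod_{a=1}^pN^{-\bar\jmath_a}\Lambda_{s+t}^{2\bar\jmath_a}\le CN^{1-2p}\Lambda_{s+t}^{4m}.$$
There are $O(N^{2p})$ terms with $p$ distinct coordinates. This proves (4).

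*Step 3: finite differences.* Put $\tau=N^{-b}$. For $0\le t\le m\tau$ we have $\Lambda_{s+t}^4\le N^2$ and
$$t\Lambda_{s+t}^4\le\max\{m\tau,\,N^{-2}s^{-1}\}\le mN^{-b}.$$
The $m$-th forward difference of $f$ at $0$, with step $\tau$, is the integral of $f^{(m)}(t_1+\dots+t_m)$ over $[0,\tau]^m$. Therefore
$$
\Big|\sum_{j=0}^m(-1)^j\binom mjf(j\tau)\Big|\le\int_0^{m\tau}t^{m-1}|f^{(m)}(t)|\,dt\le CN^{3-b(m-1)}\le CN^{-D}.\tag{5}
$$

*Step 4: relaxation.* Let $t=j\tau$ with $1\le j\le m$, and put $r=1+(s-t)\omega$. Let $W'$ be an independent copy of $W$. Then $\tilde H=(A_t+\sqrt sW')/\sqrt r$ is a generalized Wigner matrix, and in law
$$Y_t=\sqrt{r+t}\,\big(e^{-T/2}\tilde H+\sqrt{1-e^{-T}}\,W\big),\qquad e^{-T}=\frac r{r+t}.$$
Here $t/2\le T\le 2t$ and $r+t=1+O(1/N)$.

By rigidity, the prefactor changes bulk gaps by at most $N^{-1+b}$ w.o.p. So (I2) and Lemma 4(a) show that $\mathbf g(Y_{j\tau})$ is $N^{-1+2b}$-universal. By (5) and Lemma 4(b), so is $\mathbf g(Y_0)$. ∎

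## 5. Eigenvectors have no arithmetic structure

In this section and the next we set
$$\kappa=b/(16q),\qquad Q=N^\kappa.$$
Let $\varphi_e$ be the characteristic function of $\xi_e$, and let $\hat\xi_e$ be an independent copy of $\xi_e$. For real $a$ define
$$[a]_e=\big(1-|\varphi_e(a)|^2\big)^{1/2}=2^{-1/2}\big\|e^{\mathrm ia(\xi_e-\hat\xi_e)}-1\big\|_{L^2}.$$
A similar quantity is used by Tao and Vu [16].

The function $[\cdot]_e$ is even and subadditive. The moment bounds give $[a]_e\le C|a|$ for all $a$, and $[a]_e\ge c|a|$ for $|a|\le c$. It follows that
$$\text{in any interval of length }c,\text{ the set }\{a:[a]_e\le h\}\text{ has diameter at most }Ch.\tag{6}$$
For $i\ne j$, we write $[\cdot]_{ij}$ when $e$ is the coordinate $\operatorname{Re}H_{ij}$.

**Lemma 7.** Let $1\le p\le2q$. The following holds w.o.p. Suppose that $V\in\mathbb F^{N\times p}$ has orthonormal columns, that its rows satisfy $|V_i|^2\le Q/N$, and that $|HV-V\Delta|\le N^{-1/2}$ for some real diagonal matrix $\Delta$ with $\|\Delta\|\le3$. Then for every $j$ and every $y\in\mathbb F^p$ with $N^{-2b}\le|y|\le N^{1/2-4b}$, at least $N/3$ indices $i\neq j$ satisfy
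$$\big[\sqrt N\operatorname{Re}(V_iy)\big]_{ij}\ge N^{-3b}.$$

*Proof.* Put $n=\beta p$ and identify $\mathbb F^p$ with $\mathbb R^n$. Note that $n\kappa\le b/4$.

Suppose that $\|H\|\le3$ and that the conclusion fails for some $V,\Delta,j,y$. Round $y$ and $\Delta$ to a grid of mesh $N^{-2}$, keeping their names. There are only polynomially many resulting triples $(j,y,\Delta)$, so it suffices to treat one. Put
$$\rho=N^{-3b}/|y|,\qquad\text{so that}\qquad \tfrac12N^{-1/2+b}\le\rho\le2N^{-b}.$$
Round each row of $\sqrt NV$ to $\rho\mathbb Z^n$. The resulting matrix $X$ satisfies
$$|HX-X\Delta|^2\le C\rho^2N.\tag{7}$$
It also belongs to the deterministic set $\mathcal X$ of matrices with rows in $\rho\mathbb Z^n$ such that:

- $|X_i|\le2\sqrt Q$ for all $i$;
- $\|N^{-1}X^*X-\mathrm{Id}\|\le1/4$;
- $[\operatorname{Re}(X_iy)]_{ij}\le CN^{-3b}$ for at least $N/2$ indices $i\ne j$.

*The size of $\mathcal X$.* Put $\ell=\sqrt Q/\rho\ge N^b/2$. Each row has at most $C\ell^n$ possible values.

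For a row subject to the third condition, fix all its real coordinates except the one with the largest coefficient, in absolute value, in the linear form $\operatorname{Re}(X_iy)$. As that coordinate varies, the form runs through an arithmetic progression with at most $C\ell$ terms. The step lies between $N^{-3b}/\sqrt n$ and $N^{-3b}$. By (6), each interval of length $c$ contains $O(1)$ admissible terms. So the number of admissible terms is at most $C(1+\ell N^{-3b})\le C\ell N^{-b}$.

Summing over the at most $2^N$ choices of constrained rows gives
$$\#\mathcal X\le C^NN^{-bN/2}\ell^{\,nN}.\tag{8}$$

*The probability of (7) for a fixed $X\in\mathcal X$.* There is a deterministic set $T$ of at most $\kappa N$ indices such that
$$N^{-1}\sum_{l\in T}X_l^*X_l\ge(\kappa/4)\,\mathrm{Id}.$$
To see this, include each index independently with probability $\kappa/2$. The matrix on the left then has mean at least $(3\kappa/8)\,\mathrm{Id}$, and its entries have variance $O(Q^2/N)$. So both requirements hold with probability tending to one.

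Condition on the entries $H_{il}$ with $i,l\notin T$. For $i\notin T$, the $i$-th row of $HX-X\Delta$ is
$$Z_i=\sum_{l\in T}H_{il}X_l+z_i,$$
with $z_i$ fixed. These rows are independent. If $\theta\in\mathbb F^p$ and $|\theta|\le c\sqrt{N/Q}$, then
$$\big|\mathbb Ee^{\mathrm i\operatorname{Re}(Z_i\theta)}\big|\le\exp\Big(-\frac cN\sum_{l\in T}|X_l\theta|^2\Big)\le e^{-c\kappa|\theta|^2/4}.$$

Average over a Gaussian $\theta$ with covariance $2\rho^{-2}\mathrm{Id}_n$. It lies in the stated range w.o.p., so
$$\mathbb Ee^{-|Z_i|^2/\rho^2}\le C\rho^n.$$
By Markov's inequality, (7) has probability at most $C^N\rho^{n(1-\kappa)N}$.

By (8), the union bound over $\mathcal X$ is at most
$$\big(CN^{-b/2}Q^{n/2}\rho^{-n\kappa}\big)^N\le\big(CN^{-b/2+n\kappa}\big)^N\le\big(CN^{-b/4}\big)^N.$$
This is negligible. ∎

## 6. Proof of Theorem 1

We first record a perturbation bound for a cluster of eigenvalues. It requires no lower bound on the gaps inside the cluster.

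**Lemma 8.** Let $x_1\le\dots\le x_N$. Let $J$ be an interval of at most $Q$ labels, and let $d_l$ be the distance from $x_l$ to the convex hull of $\{x_k:k\in J\}$. Assume that $d_l\ge1$ for $l\notin J$ and that $\sum_{l\notin J}d_l^{-1}\le Q$.

Let $Y=\operatorname{diag}(x)+S$, where $S$ is self-adjoint, all its entries have modulus at most $\zeta$, and $0<Q\zeta\le1/10$. Let $(\tilde x_k)_{k\in J}$ be the ordered eigenvalues of the block $Y_{JJ}$. Then
$$|\lambda_k(Y)-\tilde x_k|\le4Q^2\zeta^2\qquad(k\in J).$$

*Proof.* Let $z$ be a real number within $1/2$ of the convex hull, and put $w=\operatorname{diag}(|x_l-z|^{-1/2})_{l\notin J}$. Then $|w|^2\le2Q$, so
$$\|wS_{J^cJ^c}w\|\le2Q\zeta\le1/5.$$
Thus $w(Y-z)_{J^cJ^c}w$ is within $1/5$ of a diagonal matrix of signs. It has exactly $\min J-1$ negative eigenvalues, and its inverse has norm at most $5/4$.

The Schur complement of $(Y-z)_{J^cJ^c}$ in $Y-z$ therefore differs from $Y_{JJ}-z$ by a matrix of norm at most
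$$\tfrac54|S_{JJ^c}w|^2\le3Q^2\zeta^2.$$
Each $\tilde x_k$ lies within $Q\zeta$ of the convex hull, so we may take $z=\tilde x_k\pm4Q^2\zeta^2$. By additivity of inertia, $Y-z$ has at least $k$ negative eigenvalues for the upper sign, and at most $k-1$ for the lower sign. ∎

We now prove the theorem.

*Step 1: clusters.* Let $x_l=N\lambda_l(H)$, with orthonormal eigenvectors $u_l$. Cut $\{1,\dots,N\}$ between $l$ and $l+1$ whenever $x_{l+1}-x_l\ge1$. Let $J_1,\dots,J_p$ be the pieces that meet $K$, and let $J$ be their union. Then $p\le2q$.

Since $N(\gamma_{l+1}-\gamma_l)\ge\pi$, rigidity gives, w.o.p.,
$$|x_l-x_k|\ge\pi|l-k|-N^{\kappa/4}\qquad\text{for }k,l\in[\alpha N/2,(1-\alpha/2)N].$$
Hence each $J_a$ has at most $N^{\kappa/4}$ elements. By monotonicity, eigenvalues $x_l$ with labels outside this range are at distance at least $cN$ from each cluster. So, for each $J_a$, the sum $\sum_{l\notin J_a} d_l^{-1}$ is $O(N^{\kappa/4})$.

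Thus there is an event $\Omega$, determined by $H$ and holding w.o.p., on which:

- $\|H\|\le3$, $\#J\le Q$, and each $J_a$ satisfies the hypotheses on $J$ in Lemma 8;
- $\|u_l\|_\infty^2\le Q/N$ for all $l$, and $\sum_{l\in J}|u_l(i)|^2\le Q/N$ for all $i$;
- the conclusion of Lemma 7 holds for every $p\le 2q$.

On $\Omega$, let $U_a$ be the matrix with columns $(u_l)_{l\in J_a}$. Let $\mathcal M$ be the real Hilbert space of $p$-tuples of self-adjoint matrices over $\mathbb F$ of sizes $\#J_a$. Its dimension $d$ is at most $Q^2$. Define $\Pi Y=(U_a^*YU_a)_{a\le p}\in\mathcal M$. The adjoint map $\Pi^*\Xi=\sum_aU_a\Xi_aU_a^*$ is an isometry.

For $M\in\mathcal M$, label the ordered eigenvalues $\tilde x_k$ of its $a$-th component by $k\in J_a$. Put
$$\tilde{\mathbf g}(M)=(\tilde x_{k_a+1}-\tilde x_{k_a})_{a\le q}.$$
Off $\Omega$ we set $\tilde{\mathbf g}=0$.

*Step 2: resampling.* Form $H'$ by resampling each coordinate of $H$, independently, with probability $\mathsf p=N^{-2+8b}$. Then $H'$ has the same law as $H$. Let $W$ be independent of $(H,H')$, and put
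$$M_s=N\,\Pi(H'+\sqrt sW),\qquad s_0=N^{-3+12b},\qquad s_1=N^{-2+b}.$$
Fix an integer $m\ge D/b$, and let $s\in\{0\}\cup\{s_0+js_1:0\le j\le m\}$.

W.o.p., at most $2N^{8b}$ coordinates are resampled, each changes by at most $Q/\sqrt N$, and $|u_l^*Wu_{l'}|\le Q/\sqrt N$ for all $l,l'$. In the eigenbasis of $H$, the entries of $N(H'-H+\sqrt sW)$ are then bounded by
$$4Q^2N^{-1/2+8b}+Q\sqrt{Ns}\le\zeta:=N^{-1/2+9b}.$$
Applying Lemma 8 to each $J_a$ gives, w.o.p.,
$$\|\tilde{\mathbf g}(M_s)-\mathbf g(H'+\sqrt sW)\|_\infty\le N^{-1+19b}.\tag{9}$$
Also $|M_{s_0}-M_0|\le Q^2\sqrt{Ns_0}=Q^2N^{-1+6b}$ w.o.p. By Weyl's inequality and (9) with $s=0$, w.o.p.
$$\|\tilde{\mathbf g}(M_{s_0})-\mathbf g(H')\|_\infty\le2N^{-1+19b}.\tag{10}$$

*Step 3: Fourier decay.* Put $R_1=N^{1/2-2b}$ and $R_2=N^{1-5b}$. We claim that, on $\Omega$,
$$\big|\mathbb E\big[e^{\mathrm i\langle\Xi,M_0\rangle}\,\big|\,H\big]\big|\le e^{-N^b}\qquad\text{for all }\Xi\in\mathcal M\text{ with }R_1\le|\Xi|\le R_2 .\tag{11}$$

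Let $T=\Pi^*\Xi$ and $a_e=\sqrt N\operatorname{tr}(TE_e)$. Then $\langle\Xi,M_0\rangle=\sum_ea_e\sqrt Nh'_e$. The coordinates $h'_e$ are independent given $H$. So the left side of (11) is at most
$$\prod_e\big(1-\mathsf p+\mathsf p|\varphi_e(a_e)|\big)\le\exp\Big(-\frac{\mathsf p}2\sum_e[a_e]_e^2\Big).\tag{12}$$

We have $\sum_j|T\mathbf e_j|^2=|\Xi|^2$ and $|T\mathbf e_j|^2\le|\Xi|^2Q/N$. Hence at least $N/(2Q)$ columns satisfy $|T\mathbf e_j|^2\ge|\Xi|^2/(2N)$.

For such a column, write $2T\mathbf e_j=Vy$, where the $a$-th column of $V$ is a unit vector in the range of $U_a$. Then $V$ has orthonormal columns and $|V_i|^2\le Q/N$. The eigenvalues of $H$ labelled by $J_a$ lie in an interval of length $Q/N$. Thus $|HV-V\Delta|\le\sqrt p\,Q/N$ for a suitable diagonal $\Delta$ with $\|\Delta\|\le3$. Moreover,
$$N^{-2b}\le|y|=2|T\mathbf e_j|\le2\sqrt Q\,N^{1/2-5b}\le N^{1/2-4b}.$$
So Lemma 7 applies.

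If $e$ is the coordinate $\operatorname{Re}H_{ij}$ with $i\ne j$, then $a_e=2\sqrt N\operatorname{Re}T_{ij}=\sqrt N\operatorname{Re}(V_iy)$. Each unordered pair $\{i,j\}$ is counted at most twice. Therefore at least $N^2/(12Q)$ coordinates satisfy $[a_e]_e\ge N^{-3b}$. The right side of (12) is then at most $\exp(-N^{2b}/(24Q))$, which proves (11).

*Step 4: the second extrapolation.* Condition on $H\in\Omega$. Then $M_s$ is $M_0$ plus an independent Gaussian vector in $\mathcal M$ with covariance $(2Ns/\beta)\,\mathrm{Id}$. Put $v_i=2Ns_i/\beta$, so that
$$v_0\ge N^{-2+12b},\qquad v_1\le2N^{-1+b}.$$
Define functions on $\mathcal M\cong\mathbb R^d$ by
$$\Phi(M)=\mathbf 1\{\tilde{\mathbf g}(M)\in B,\ |M|\le N^2\},\qquad \psi(M)=\mathbb E[\Phi(M+M_{s_0})\mid H].$$
Then $0\le\psi\le1$ and $\|\Phi\|_{L^1}\le(2N^2)^d$. By (11) and the inequality $v_0R_2^2/4\ge N^b$,
$$|\hat\psi(\Xi)|\le(2N^2)^de^{-N^b}e^{-v_0|\Xi|^2/4}\qquad\text{for }|\Xi|\ge R_1.$$

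Split $\psi=\psi_1+\psi_2$, where $\hat\psi_1=\hat\psi\,\mathbf 1_{|\Xi|\le R_1}$. Fourier inversion gives $\|\psi_2\|_\infty\le N^{4d}e^{-N^b}$. This is negligible, because $d\le N^{b/8}$. In particular $\|\psi_1\|_\infty\le2$.

Let $\triangle$ be the Laplacian on $\mathcal M$. Bernstein's inequality for band-limited functions, applied in each coordinate, gives
$$\|\triangle^m\psi_1\|_\infty\le2(dR_1^2)^m.$$
The heat semigroup contracts $L^\infty$. Therefore
$$\big\|(1-e^{v_1\triangle/2})^m\psi\big\|_\infty\le2\big(dv_1R_1^2/2\big)^m+2^m\|\psi_2\|_\infty\le CN^{-D},$$
where we used $dv_1R_1^2/2\le Q^2N^{-3b}\le N^{-b}$.

Now $(e^{jv_1\triangle/2}\psi)(0)=\mathbb E[\Phi(M_{s_0+js_1})\mid H]$, and $|M_{s_0+js_1}|\le N^2$ w.o.p. Averaging over $H$ gives, uniformly in $B$,
$$\sum_{j=0}^m(-1)^j\binom mj\,\mathbb P\big(\tilde{\mathbf g}(M_{s_0+js_1})\in B\big)=O(N^{-D}).\tag{13}$$

*Step 5: conclusion.* For $1\le j\le m$ we have $s_0+js_1\in[N^{-2+b},N^{-1}]$. By Proposition 6, (9) and Lemma 4(a), the vector $\tilde{\mathbf g}(M_{s_0+js_1})$ is $2N^{-1+19b}$-universal. By (13) and Lemma 4(b), so is $\tilde{\mathbf g}(M_{s_0})$.

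By (10) and Lemma 4(a), $\mathbf g(H')$ is $4N^{-1+19b}$-universal. Since $H'$ has the law of $H$ and $19b<\varepsilon$, Theorem 1 follows. ∎

## 7. Proofs of the corollaries

**Proof of Corollary 2(a).** Put $\eta=N^{-1+\varepsilon}$. Apply Theorem 1 to $B_y=\{O>y\}$ and integrate over $|y|\le\|O\|_\infty$. If $x\in\partial_\eta B_y$, then $|O(x)-y|\le C\eta\operatorname{Lip}(O)$. Hence $\int\mu(\partial_\eta B_y)\,dy\le C\eta\operatorname{Lip}(O)$. ∎

**Proof of Corollary 2(b).** For a product of intervals $B$, the set $\partial_\eta B$ lies in $2q$ coordinate slabs of width $2\eta$. Since $\varepsilon$ is arbitrary, it suffices to prove, for bulk $k$,
$$\mathbb P\big(g_k(W)\in[u,u+h]\big)\le CN^\varepsilon h\qquad(u\in\mathbb R,\ h>0).\tag{14}$$

On the ordered chamber, the variables $x_l=N\lambda_l(W)$ have density
$$p(x)\propto\prod_{j<l}(x_l-x_j)^\beta\, e^{-\beta|x|^2/(4N)}.$$
Define a vector field by $\theta_l=0$ for $l\le k$ and $\theta_l=(1+x_l-x_{k+1})^{-1}$ for $l>k$. Then $\theta\cdot\nabla g_k=1$, and
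$$
-\frac{\operatorname{div}(p\theta)}p=\sum_{l>k+1}\theta_l^2+\beta\sum_{k<j<l}\theta_j\theta_l+\frac\beta{2N}\sum_lx_l\theta_l-\beta\sum_{j\le k<l}\frac{\theta_l}{x_l-x_j}.
$$
The last sum is nonnegative. So the right side is at most $C(1+\|W\|)(\sum_l\theta_l)^2$. By rigidity, this bound has expectation $O(N^\varepsilon)$.

Let $\psi$ increase linearly from $0$ to $1$ on $[u,u+h]$ and be constant elsewhere. Since $p$ vanishes on the boundary of the chamber, integration by parts gives
$$\mathbb E\,\psi'(g_k)=-\mathbb E\big[\psi(g_k)\operatorname{div}(p\theta)/p\big]\le CN^\varepsilon.$$
This is (14). ∎

**Proof of Corollary 2(c).** The upper bound is part (b). For the lower bound, let $s_4$ be the fourth cumulant of $\xi_e$. Landon and Sosoe [10, Theorem 1.4] computed the mean of a bulk eigenvalue up to $o(1/N)$. Subtracting their formulas for $H$ and for $W$ gives
$$N\,\mathbb E\big[\lambda_k(H)-\lambda_k(W)\big]=\frac{s_4}4(\gamma_k^3-2\gamma_k)-\frac{\gamma_k}2+o(1).$$
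The polynomial on the right is not constant. By telescoping, some bulk $k$ satisfies
$$|\mathbb Eg_k(H)-\mathbb Eg_k(W)|\ge c/N.$$

By rigidity, both gaps lie in $[0,N^\varepsilon]$ w.o.p. Their second moments are polynomially bounded. Hence
$$c/N\le N^\varepsilon d_K\big(g_k(H),g_k(W)\big)+O(N^{-2})$$
for every $\varepsilon>0$, as required. ∎

When $s_4\ne0$, as for $\pm1$ entries, the cubic term shows that this lower bound is not an effect of the normalization of the diagonal.

**Proof of Corollary 3.** Let $B_x=(-\infty,xN^{-1/(\beta+1)}]^q$, and put
$$S_q(H,x)=\mathbb E\binom{\mathcal N_H(x)}q=\sum_{k_1<\dots<k_q\text{ bulk}}\mathbb P(\mathbf g(H)\in B_x).$$

For $W$, the stated Poisson limit is known. It goes back to Ben Arous and Bourgade [2] for $\beta=2$ and to Feng, Tian and Wei [8] for $\beta=1$. We use the form in [3, Theorem 1.2], which counts the gaps with $\lambda_k\in I$. Rigidity converts that restriction into our restriction on labels.

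All moments of $\mathcal N_W(x)$ are bounded in $N$. For $\beta=1$, this follows from the factorial moment estimates for the number of all close pairs in [8, §§4–7].

For $\beta=2$, use the determinantal structure [1] and the bulk bounds $\rho_1\le CN$ and $\rho_2(y,y')\le CN^4(y-y')^2$ on the correlation functions [2, §2]. By rigidity, only eigenvalues in a compact subset of $(-2,2)$ matter. Split a set of $q$ small gaps into runs of consecutive gaps. By the Hadamard–Fischer inequality, the expected count is bounded by a sum of products over the runs. A run of $n\ge2$ eigenvalues contributes at most $CN^{n+2}N^{-4(n+1)/3}=O(1)$.

By uniform integrability, in both cases
$$S_q(W,x)\to(\mathsf c_\beta x^{\beta+1})^q/q!.$$

Apply Theorem 1 with $\varepsilon=1/4$ and $D=q+1$. For fixed $0<h<x$ and large $N$, we have $\partial_{N^{-3/4}}B_x\subset B_{x+h}\setminus B_{x-h}$. Summing over the labels gives
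$$|S_q(H,x)-S_q(W,x)|\le C\big(S_q(W,x+h)-S_q(W,x-h)\big)+C/N,$$
where $C$ does not depend on $h$. Let $N\to\infty$ and then $h\to0$. All factorial moments of $\mathcal N_H(x)$ converge to those of the Poisson law of mean $\mathsf c_\beta x^{\beta+1}$. The method of moments [4, §30] completes the proof. ∎
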